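\documentclass[12pt]{amsart}

\usepackage{amsfonts,amssymb,amsthm,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\C}{{\mathbb{C}}}
\newcommand{\Q}{{\mathbb{Q}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\E}{{\mathbb{E}}}
\renewcommand{\P}{{\mathbb{P}}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\lct}{lct}
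\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Effective freeness on complete K\"ahler manifolds]{Effective freeness of adjoint line bundles on complete K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $L$ be a positive Hermitian line bundle on an $n$-dimensional manifold $X$ admitting a complete K\"ahler metric. We prove that $K_X+L$ has a square integrable holomorphic section which is nonzero at a given point if $X$ has volume greater than $n^n$ and every $d$-dimensional subvariety through the point has volume at least $n^d$. The constant $n$ is optimal, and neither compactness, algebraicity nor bounded geometry is assumed. The result contains Fujita's freeness conjecture. As applications, we obtain sharp statements for weighted Bergman spaces, covering spaces and weakly pseudoconvex manifolds.
\end{abstract}

\maketitle

\tableofcontents

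\section{Introduction and Statement of the Main Theorem}
Throughout, $X$ is a connected complex manifold of dimension $n\geq1$ with canonical bundle $K_X$, and $L$ is a holomorphic line bundle on $X$. Our starting point is the following problem from \cite{F}.
\begin{conjecture}[Fujita]\label{fujita}
If $X$ is projective and $L$ is ample, then $K_X+mL$ is globally generated for $m\geq n+1$ and very ample for $m\geq n+2$.
\end{conjecture}
The freeness assertion was proved in dimensions two to five in \cite{R}, \cite{EL}, \cite{K} and \cite{YZ}. For general $n$, Angehrn and Siu \cite{AS} gave a quadratic bound. Heier \cite{Hei} combined their method with that of Helmke \cite{Hel} and obtained freeness for
\[m\geq(e+\tfrac12)n^{4/3}+\tfrac12n^{2/3}+1.\]
Ghidelli and Lacini \cite{GL} lowered the order to $n\log\log n$, and Han \cite{Han} found a linear bound. The conjectured bound was reached in a recent preprint of OpenAI.
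\begin{theorem}[\cite{O}]\label{openai}
If $X$ is projective and $L$ is ample, then $K_X+mL$ is globally generated for $m\geq n+1$.
\end{theorem}
On noncompact manifolds, Takayama carried out the method of \cite{AS}. Recall that $X$ is {\it weakly pseudoconvex} if it has a smooth plurisubharmonic (psh) exhaustion function.
\begin{theorem}[\cite{T}]\label{takayama}
If $X$ is weakly pseudoconvex and $L$ is positive, then $K_X+mL$ is globally generated for $m>\frac12n(n+1)$.
\end{theorem}
The number $n+1$ in Theorem \ref{openai} cannot be lowered. Our aim is to remove the hypothesis that $X$ be projective. We prove the sharp statement in the generality of the $L^2$ estimates for $\bar\partial$, with a section that is square integrable for the given metric of $L$.

The proof in \cite{O} minimizes a functional over the bases of the finite-dimensional spaces $H^0(X,kL)$, and it uses that these form a graded ring. In our situation the available spaces are those of $L^2$ sections of $K_X+kL$. They do not form a ring, and they may have infinite dimension even if $X$ has finite volume. We therefore work with the singular metrics that arise as limits of such sections, and we count sections only through these limits. Moreover, we have only approximate minimizers at our disposal, so the first variation of \cite{O} has to be replaced by a gain of uniform size. This gain comes from a volume estimate in a tube around a subvariety (Lemma \ref{tube}).

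Several ideas are borrowed. The exponential functional, and the use of the Brunn--Minkowski inequality along its center, are due to \cite{O}, although no result of that paper is used. Moving to a general point of the center goes back to \cite{AS}. Our convex sets are variants of the Okounkov bodies of \cite{KK}, \cite{LM} and of their transcendental analogs \cite{DRWXZ}. For envelopes with prescribed singularities, see \cite{RW}. The final step uses the interpolation of valuations of Xu and Zhuang \cite{XZ} and a weighted form of the Minkowski--Radon inequality for centroids. The latter plays the role which basis divisors compatible with a fixed divisor play in \cite{AZ}.

We write metrics of $L$ as $e^{-2\varphi}$ and put $dd^c=\frac i\pi\partial\bar\partial$, so that $dd^c\varphi$ represents $c_1(L)$. A {\it subvariety} is an irreducible closed analytic subset. The following theorem is proved in Section \ref{sectionproof}. The integrals in its hypotheses may be infinite.
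\begin{theorem}[Main Theorem]\label{main}
Assume that $X$ admits a complete K\"ahler metric. Let $e^{-2\varphi}$ be a possibly singular metric of $L$ with $\varphi$ psh, and let $X_0\subset X$ be an open set on which $\omega=dd^c\varphi$ is smooth and positive definite. Let $x\in X_0$. Assume that
\[\int_{X_0}\omega^n>n^n\qquad\text{and}\qquad\int_{W\cap X_0}\omega^d\geq n^d\]
for every subvariety $W\subset X$ with $x\in W$ and $1\leq d=\dim W\leq n-1$. Then there is a holomorphic section $f$ of $K_X+L$ with
\[f(x)\neq0\qquad\text{and}\qquad\int_X|f|^2e^{-2\varphi}<\infty.\]
\end{theorem}
The complete metric need not be related to $\omega$. The weight $\frac n2\log(1+|z|^2)$ on $\C^n$, or the bundle $\cO(n)$ on $\P^n$, shows that the constant is optimal and that the first inequality has to be strict. For projective $X$ and ample $L$, the statement is the numerical form of Fujita's conjecture \cite[Conjecture 2]{K}. Applied to $mL$, it gives Theorem \ref{openai}, and hence the bound of \cite{Hei}. We do not settle the very ampleness half of Conjecture \ref{fujita}.

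\section{Estimates for Convex Sets}
The constant in the Main Theorem comes from the next two lemmas. In both, $\Delta\subset\R_{\geq0}^n$ is a convex set with nonempty interior which contains $0$. It may be unbounded. Given a linear form $\lambda\geq0$ on $\R^n_{\geq0}$ with $\int_\Delta e^{-\lambda}<\infty$, we write $\E$ for the mean with respect to the probability measure on $\Delta$ with density proportional to $e^{-\lambda}$.

\begin{lemma}\label{mean}
Let $n=c+d$ with $c,d\geq1$. Write points as $(a,b)\in\R^c\times\R^d$, put $|b|=\sum b_j$, and let $\lambda$ depend only on $a$. Let $\delta,\vartheta>0$, and assume that the projection $\Sigma$ of $\Delta\cap\{\lambda\leq\delta\}$ to $\R^d$ satisfies $d!\vol\Sigma\geq\vartheta^d$. Then
\[\E\,e^{-\tau|b|}\leq\Big(1+\frac{\tau d\vartheta}{n+1+\delta}\Big)^{-1}\qquad(\tau>0).\]
\end{lemma}
\begin{proof}
Let $m(b)$ be the integral of $e^{-\lambda}$ over the fiber of $\Delta$ above $b$. For $0<\eta<1$, put $q=(1-\eta)^ce^{-\eta\delta}$. The convexity of $\Delta$ gives
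\[m((1-\eta)b+\eta b')\geq q\,m(b)\qquad(b'\in\Sigma).\]
Let $r(u)=(d!\vol\{m>u\})^{1/d}$ and $I_j=\int_0^\infty r(u)^j\,du$. Among subsets of $\R^d_{\geq0}$ of given volume, the integral of $|b|$ is smallest for a simplex $\{|b|\leq r\}$. Hence
\[\E|b|\geq\frac d{d+1}\,\frac{I_{d+1}}{I_d}.\]
The left side is finite because the measure is log-concave. By the Brunn--Minkowski inequality, $r(qu)\geq(1-\eta)r(u)+\eta\vartheta$ whenever $r(u)>0$. Therefore
\[q^{-1}I_{d+1}\geq(1-\eta)^{d+1}I_{d+1}+(d+1)\eta(1-\eta)^d\vartheta I_d.\]
Differentiating at $\eta=0$ gives $(n+1+\delta)I_{d+1}\geq(d+1)\vartheta I_d$. So $\beta:=\E|b|\geq d\vartheta/(n+1+\delta)$.

The probability $G(u)$ that $|b|>u$ is log-concave, with $G(0)=1$. Thus $G(u)-e^{-u/\beta}$ changes sign at most once on $[0,\infty)$, from positive to negative, and its integral is zero. It follows that
\[\E\,e^{-\tau|b|}=1-\tau\int_0^\infty e^{-\tau u}G(u)\,du\leq1-\tau\int_0^\infty e^{-\tau u-u/\beta}du=\frac1{1+\tau\beta}.\qedhere\]
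\end{proof}

\begin{lemma}\label{gauge}
Let $\lambda$ have positive coefficients, and let $s(\alpha)=\inf\{u>0:\alpha\in u\Delta\}$. Then
\[\E\,e^{\lambda/2}\leq2^n\qquad\text{and}\qquad(n+1)\,\E s\leq n-\frac{\E\lambda}{n+2}.\]
\end{lemma}
\begin{proof}
The first inequality follows from $\frac12\Delta\subset\Delta$. It suffices to prove the second for the conditional measure on each ray from $0$. If the ray lies in $\Delta$, then $s=0$ and $\E\lambda=n$. Otherwise $\lambda=us$ for a constant $u>0$, and $s$ has density proportional to $s^{n-1}e^{-us}$ on $[0,1]$. Integrating the derivative of $s^n(1-s)e^{-us}$ gives
\[n-(n+1)\,\E s=\E[\lambda(1-s)].\]
The right side is at least $\E\lambda/(n+2)$, since $1-s$ has mean at least $1/(n+2)$ for the density proportional to $s^ne^{-us}$.
\end{proof}

Let $w\in\R^n_{>0}$, and let $\cN\subset\R^n_{\geq0}$ be nonempty, closed and convex. The {\it $w$-vertex} of $\cN$ is the lexicographically first point at which $\la w,\cdot\ra$ attains its minimum on $\cN$. It is additive under Minkowski sums. Distances in $\R^n$ refer to the maximum norm.

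\begin{lemma}\label{vertex}
Given finitely many such sets $\cN_q$ and $\delta>0$, there is a nonempty open set of vectors $w'\in\R^n_{>0}$ within $\delta$ of $w$ such that, for each $q$, all minimizers of $\la w',\cdot\ra$ on $\cN_q$ have distance less than $\delta$ from its $w$-vertex.
\end{lemma}
\begin{proof}
As $\theta\downarrow0$, the minimizers of a linear form $\ell_0+\theta\ell$ accumulate only at minimizers of $\ell$ on the face where $\ell_0$ is minimal. Thus $w'=w+\theta_1(e_1+\theta_2(e_2+\dots+\theta_ne_n))$ works if $\theta_n,\dots,\theta_1$ are chosen small, in this order. The property is open in $w'$, because the minimizers stay in a compact set.
\end{proof}

\section{Estimates for Spaces of Sections}
Let $X$, $L$, $\varphi$ and $X_0$ be as in the Main Theorem. The volume hypotheses are not needed in this section.

Let $\cS$ be the set of psh weights $\psi\not\equiv-\infty$ on $L$ with $\psi\leq\varphi$, endowed with the $L^1_{\rm loc}$ topology. It is convex and stable under maxima. By Choquet's lemma, a nonempty closed subset of $\cS$ which is stable under maxima has a largest element. We use the compactness properties of psh functions and Hartogs' lemma freely; see \cite{D2}. Given $y\in X_0$, take a coordinate ball $B=\{|\zeta|<1\}\Subset X_0$ centered at $y$, trivialize $L$ and $K_X$ there, and take a cutoff function $\chi$ on $B$ equal to $1$ near $y$. For small $\delta_y>0$,
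\[\varphi_y:=\varphi+\delta_y\chi\log|\zeta|\]
belongs to $\cS$ and satisfies $dd^c\varphi_y\geq\omega/2$ on $B$.

We write $\cI(\psi)$ for the ideal of germs $f$ with $|f|^2e^{-2\psi}$ locally integrable, $\lct_y(\psi)=\sup\{u:\cI(u\psi)_y=\cO_y\}$, and $\nu_y(\psi)$ for the Lelong number. We need the following standard results.
\begin{enumerate}
\item[(A)] (\cite{D1}) Let $\psi$ be a psh weight on a line bundle over $X$. Let $g$ be a $\bar\partial$-closed $(n,1)$-form with values in this bundle and compact support in $X_0$. If $dd^c\psi\geq\gamma\omega$ near that support, with $\gamma>0$, then $\bar\partial u=g$ has a solution with $\int|u|^2e^{-2\psi}\leq C\gamma^{-1}\int|g|^2_\omega e^{-2\psi}$, provided the right side is finite. This is our only use of the complete K\"ahler metric.
\item[(B)] (\cite{OT}) If $\psi$ is psh on $B$ and $\zeta\in B$, there is a holomorphic $f$ with $\int_B|f|^2e^{-2\psi}\leq1$ and $|f(\zeta)|\geq C^{-1}e^{\psi(\zeta)}$, where $C=C(n)$. Consequently $\psi\leq\psi^{(l)}+O(1)$ locally, where $\psi^{(l)}=\frac1l\log|\cI(l\psi)|$.
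\item[(C)] (\cite{DK}) We have $\lct_y(\psi^{(l)})^{-1}\geq\lct_y(\psi)^{-1}-1/l$. If $\psi_i\to\psi$ in $L^1_{\rm loc}$ and $0<u<\lct_y(\psi)$, then $e^{-2u\psi_i}$ is integrable on a fixed neighborhood of $y$ for large $i$.
\end{enumerate}

\begin{definition}
A {\it chart based at} $y\in X_0$ consists of a smooth projective modification $\pi$ of a neighborhood of $y$ and coordinates $z_1,\dots,z_n$ centered at a point above $y$. We require that the $z_j$ be quotients of germs in $\cO_y$ and that the Jacobian of $\pi$ be a unit times $\prod z_j^{k_j}$. We rescale the $z_j$ so that the closed unit polydisc is mapped into $B$. For psh $\psi$ and $\rho\in\R^n_{\geq0}$, put
\[M_\psi(\rho)=\sup\{\psi(\pi(z)):|z_j|\leq e^{-\rho_j}\}.\]
This is convex in $\rho$. A nonzero $v\in\R^n_{\geq0}$ defines a {\it monomial valuation} based at $y$, and its log discrepancy, by
\[v(\psi)=-\lim_{T\to\infty}M_\psi(Tv)/T,\qquad A(v)=\sum(k_j+1)v_j.\]
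\end{definition}
We write $v(f)=v(\log|f|)$ and take minima over ideals. The Kiselman number $v(\psi)$ is additive in $\psi$ and turns maxima into minima. It is concave, homogeneous and nondecreasing in $v$. It is upper semicontinuous on $\cS$, because $M_\psi(Tv)\leq M_\psi(0)-Tv(\psi)$. Furthermore (see \cite{BFJ}),
\begin{equation}\label{val}
v(\psi)-A(v)\leq v(\cI(\psi))\leq v(\psi),\qquad\frac{v(\psi)}{A(v)}\leq\frac1{\lct_y(\psi)}\leq\nu_y(\psi).
\end{equation}
A {\it divisorial} valuation $v_1\ord_D$ is monomial, with weights $(v_1,0,\dots,0)$, in a chart at any general point of the prime divisor $D$ above $X_0$. By Siu's theorem its values on $\cS$ do not depend on that point. Its {\it center} is $\pi(D)$. By \cite{BFJ},
\begin{equation}\label{criterion}
\lct_y(\psi)^{-1}=\sup\{v(\psi)/A(v):v\text{ divisorial with center }y\}.
\end{equation}
We let $\psi_{v,\lambda}$ be the largest $\psi\in\cS$ with $v(\psi)\geq\lambda$, or $-\infty$ if there is none.

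Let $H_k$ be the space of holomorphic sections of $K_X+kL$ with $\|f\|^2=\int|f|^2e^{-2k\varphi}<\infty$. The next definition replaces the codimension of a space of sections with prescribed vanishing.

\begin{definition}
A {\it family} $E$ is a sequence of finite-dimensional subspaces $E_k\subset H_k$. Its {\it density} is $\liminf n!\dim E_k/k^n$. Its {\it limits} are the limits of $\frac1k\log|f_k|$ along subsequences, where $f_k\in E_k$ and $\|f_k\|=1$. By the mean value inequality, they lie in $\cS\cup\{-\infty\}$. We call $E$ {\it admissible} if $-\infty$ is not a limit. In that case the limits form a compact subset of $\cS$.

Let $V_\infty$ be the supremum of the densities of admissible families. Let $V_v(\lambda)$ be the supremum over those admissible families all of whose limits satisfy $v(\psi)<\lambda$. Thus $V_v(\lambda)=0$ for $\lambda\leq0$. Put
\[Z(v)=\int_0^\infty V_v(\lambda)e^{-\lambda}\,d\lambda.\]
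\end{definition}

We first bound these quantities from below.

\begin{lemma}\label{peak}
We have $V_\infty\geq\int_{X_0}\omega^n$ and $V_v(\lambda)\geq\int_{X_0\cap\{\psi_{v,\lambda}<\varphi\}}\omega^n$.
\end{lemma}
\begin{proof}
Let $\Omega\subset X_0$ be open. It suffices to find families, of density approaching $\int_\Omega\omega^n$, each of whose limits equals $\varphi$ somewhere in $\Omega$.

Fix a small $\ep>0$. Near any point of $\Omega$, choose coordinates and a frame with $2\varphi=|\zeta|^2+O(|\zeta|^3)$. The ball of radius $r$ has $\omega^n$-volume $(1+O(r))r^{2n}$. Let $P$ be a polynomial of degree at most $(1-2\ep)kr^2$. The orthogonality of monomials and the tail bound for the Gamma distribution give, for large $k$,
\[\int_{(1-\ep)r^2\leq|\zeta|^2\leq r^2}|P|^2e^{-k|\zeta|^2}\leq e^{-\gamma kr^2}\int_{|\zeta|^2\leq(1-\ep)r^2}|P|^2e^{-k|\zeta|^2}\]
with $\gamma=\gamma(\ep)>0$. For small $r$, the same holds for the weight $e^{-2k\varphi}$ with $\gamma/2$ in place of $\gamma$.

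By Vitali's theorem, the total volume of finitely many disjoint closed balls of this kind in $\Omega$ can be made to approach $\int_\Omega\omega^n$. Take such a polynomial on each ball, cut it off in the shell, and correct the sum by the minimal solution in (A) for the weight $k\varphi$. The correction is exponentially small relative to the sum. We obtain a family of density $\sum(1-2\ep)^nr^{2n}$ whose sections have at least half of their mass on the balls. By Hartogs' lemma, each of its limits equals $\varphi$ at some point of the balls.
\end{proof}

\begin{lemma}\label{slice}
Let $\phi$ be smooth and strictly psh near a closed ball $S\subset\C^c$ centered at $0$. There is $\delta_0>0$, depending only on the radius and on a lower bound for $dd^c\phi$, with the following property. Let $\fm^N\subset\fa\subset\fm$ be an ideal at $0$ of multiplicity $e(\fa)$, and let $0<\gamma\leq\delta_0/N$. If $\psi\leq\phi$ is psh or $-\infty$, and $\psi\leq\gamma\log|\fa|+O(1)$ near $0$, then
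\[\int_{S\cap\{\psi<\phi\}}(dd^c\phi)^c\geq\gamma^ce(\fa).\]
\end{lemma}
\begin{proof}
We may take $S$ to be the unit ball. Choose a cutoff $\chi$ supported in $\frac12S$, and $\delta_0$ such that $\phi+\delta_0\chi\log|\zeta|$ is psh. Extend $dd^c\phi$ from a neighborhood of $\frac12S$ to a K\"ahler form $\theta$ on $\P^c$. The function
\[g=\max(\psi-\phi,\ \delta_0\chi\log|\zeta|)\leq0,\]
extended by zero, is $\theta$-psh and locally bounded away from $0$. Also $g\leq\gamma\log|\fa|+O(1)$. The measure $(\theta+dd^cg)^c$ has total mass $\int\theta^c$. By Demailly's comparison theorem \cite{D2}, it has mass at least $\gamma^ce(\fa)$ at $0$. The theorem of Di Nezza and Trapani \cite{DT} says that the non-pluripolar Monge--Amp\`ere measure of a $\theta$-psh function $g\leq0$ coincides with $\theta^c$ on $\{g=0\}$. Hence $\int_{\{g<0\}}\theta^c\geq\gamma^ce(\fa)$. Finally, $\{g<0\}\subset\frac12S\cap\{\psi<\phi\}$.
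\end{proof}

By \eqref{val}, the Lelong number of $\psi_{v,\lambda}$ at the base point of $v$ is at least $\lambda/A(v)$. So the last two lemmas give
\begin{equation}\label{lower}
V_v(\lambda)\geq\min(\lambda/A(v),\delta_0)^n\qquad(\lambda>0),
\end{equation}
with $\delta_0>0$ locally uniform in the base point.

Now let $W\subset X$ be a subvariety of dimension $d\geq1$ and codimension $c\geq1$, with ideal $I_W$. Let $v=v_1\ord_D$ be a divisorial valuation over an open set $X'\subset X$ whose center is an irreducible component of $W\cap X'$. We then say that $v$ lies {\it along} $W$. The ideals $\fa_p=\{f:v(f)\geq p\}$ are coherent on $X'$. Let $e(\fa_p)$ denote the multiplicity at a general point of the center, and put $e_v=\inf_{p>0}e(\fa_p)/p^c$. By \eqref{val}, $\fa_p\subset I_W^{\lceil p/A(v)\rceil}$ at such a point. So
\begin{equation}\label{ev}
e_v\geq A(v)^{-c}.
\end{equation}

\begin{lemma}\label{tube}
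Let $\theta>0$ satisfy $\theta^d<\int_{W\cap X_0}\omega^d$. There are a compact set $K\subset W_{\rm reg}\cap X_0$ and $\delta_1>0$ such that every $v$ along $W$ whose center contains $K$ satisfies
\[V_v(\lambda)\geq\binom nd\theta^de_v\lambda^c\qquad\text{for }0<\lambda\leq\delta_1v(I_W).\]
\end{lemma}
\begin{proof}
Choose finitely many disjoint closed coordinate boxes $S\times Q\subset X_0$, with balls $S\subset\C^c$ and $Q\subset\C^d$, in which $W=\{0\}\times Q$ and $\omega$ is close to the standard form. By Vitali's theorem on $W_{\rm reg}$ and Fubini's theorem, we can arrange the following: an open set which meets every slice $S\times\{q\}$ in $\omega^c$-volume at least $u$ has $\omega^n$-volume at least $\binom nd\theta^du$. Let $K$ be the union of the sets $\{0\}\times Q$. Let $2\delta_1$ be a constant as in Lemma \ref{slice} for all the slices.

For large $l$, put $p=l\lambda-A(v)$. By (B) and \eqref{val}, $\psi_{v,\lambda}\leq\frac1l\log|\fa_p|+O(1)$ near $K$. Also $I_W^N\subset\fa_p$ for $N=\lceil p/v(I_W)\rceil\leq2\delta_1l$. The sheaves $\cO/\fa_p^j$ are finite over $Q$, and their fiber dimensions are at least their generic ranks. So the restriction of $\fa_p$ to any slice has multiplicity at least $e(\fa_p)$. By Lemma \ref{slice}, $\{\psi_{v,\lambda}<\varphi\}$ meets every slice in volume at least $e_v(p/l)^c$. Let $l\to\infty$ and apply Lemma \ref{peak}.
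\end{proof}

Next we express $Z$ through a convex set. For the rest of this section, fix a chart based at $y$ and a vector $w\in\R^n_{>0}$. Choose $0\neq g\in\cO_y$ with all $gz_j\in\cO_y$, and take $B$ so small that these germs are holomorphic near $\bar B$. The Newton polyhedron of a psh function is
\[\cN(\psi)=\{\alpha\in\R^n:\la v,\alpha\ra\geq v(\psi)\text{ for all }v\in\R^n_{>0}\}.\]
By concavity, $v(\psi)=\min_{\cN(\psi)}\la v,\cdot\ra$ for $v\in\R^n_{>0}$. Hence $\cN(\psi)$ and its $w$-vertex $\alpha(\psi)$ are additive and positively homogeneous in $\psi$. It follows that
\[\Delta=\{\alpha(\psi):\psi\in\cS\}\subset\R^n_{\geq0}\]
is convex and contains $0=\alpha(\varphi)$. For holomorphic $f$ we write $f\circ\pi=\sum f_\beta z^\beta$.

\begin{lemma}\label{conc}
Let finitely many psh functions $\psi_q$ on $B$ and $\delta>0$ be given. There are $\kappa>0$ and $w'\in\R^n_{>0}$ within $\delta$ of $w$, with $\Q$-linearly independent entries, such that the following holds for each $q$.
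\begin{enumerate}
\item Let $T$ be sufficiently large. If $f_k$ are holomorphic on $B$ and $\limsup\frac1kM_{\log|f_k|}\leq M_{\psi_q}$ pointwise, then for large $k$
\[\sum_{|\beta/k-\alpha(\psi_q)|\geq\delta}|f_{k,\beta}|\,e^{-T\la w',\beta\ra}\leq\exp\big(kM_{\psi_q}(Tw')-k\kappa T\big).\]
\item For large $l$, there is a germ in $\cO_y$ whose exponent $\beta$ of least $w'$-weight satisfies $|\beta/l-\alpha(\psi_q)|<\delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Apply Lemma \ref{vertex} with $\delta/2$. Choose $w'$ and $\theta>0$ such that $w'$ and all $w''=w'\pm\theta e_j$ lie in the resulting open set. Write $\psi=\psi_q$ and $\alpha=\alpha(\psi)$. Evaluating at a minimizer for $w''$ gives
\begin{equation}\label{wpp}
w''(\psi)\geq w'(\psi)+\theta(\pm\alpha_j-\delta/2).
\end{equation}

If $\beta$ occurs in the sum in (1), choose $j$ and the sign so that $\pm\beta_j/k\leq\pm\alpha_j-\delta$. By Cauchy's inequality at $Tw''$ and \eqref{wpp}, the corresponding term is at most
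\[\exp k\big(M_\psi(0)+1-Tw'(\psi)-T\theta\delta/2\big)\]
for large $k$. For a large constant $C$, the terms with $\la w',\beta\ra\geq Ck$ have a sum below this bound, by Cauchy's inequality at $\rho=0$. There are $O(k^n)$ other terms. Since $M_\psi(Tw')=-Tw'(\psi)+o(T)$, assertion (1) holds with $\kappa=\theta\delta/4$.

For (2), use \eqref{val} to choose $f\in\cI(l\psi)_y$ with $w'(f)\leq lw'(\psi)$. Its leading exponent also satisfies $\la w'',\beta\ra\geq lw''(\psi)-A(w'')$. By \eqref{wpp}, $\pm\beta_j/l\geq\pm\alpha_j-\delta/2-O(1/l)$.
\end{proof}

\begin{proposition}\label{body}
\begin{enumerate}
\item $V_w(\lambda)\leq n!\vol(\Delta\cap\{\la w,\cdot\ra\leq\lambda\})$.
\item Let $\cT\subset\cS$, let $O\subset\alpha(\cT)$ be a bounded open set, and let $0<\ep<1$. There are an admissible family of density at least $n!\vol O-\ep$ and finitely many $\psi_q\in\cT$ such that every limit $\psi$ of the family satisfies
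\[\cN(\psi)\cap O\neq\emptyset\quad\text{and}\quad\psi\leq(1-\ep)\max_q\psi_q+O(1)\ \text{ near }y.\]
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Let $E$ be admissible with $w<\lambda$ on its limits. Let $\Delta'$ be the $\delta$-neighborhood of $\Delta\cap\{\la w,\cdot\ra\leq\lambda\}$. Suppose that, for infinitely many $k$, some unit vector $f_k\in E_k$ has $f_{k,\beta}=0$ for all $\beta\in k\Delta'$. Pass to a limit $\psi$. Then $\frac1kM_{\log|f_k|}\to M_\psi$ and $\la w,\alpha(\psi)\ra<\lambda$. The sum in Lemma \ref{conc}(1) for $\psi$ contains all nonzero terms of $f_k$. This gives $M_\psi(Tw')\leq M_\psi(Tw')-\kappa T$, which is absurd. Hence $\dim E_k\leq\#(k\Delta'\cap\Z^n)$ for large $k$. Let $\delta\to0$.

(2) The assertion becomes stronger as $\ep$ decreases, and the volume of $O'=O\cap(1-\ep)O$ tends to that of $O$ as $\ep\to0$. So it suffices to fix $\ep$ and obtain densities approaching $n!\vol O'$. Take $\eta>0$ so small that
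\begin{equation}\label{eta}
\eta\Big(n\,w(g)+\sum w_j\Big)<\ep\delta_y\,w(\fm_y).
\end{equation}
For small $\eta$, we can fill nearly all of $O'$ with disjoint closed cubes $Q_q=\alpha_q+[0,\eta]^n$ such that $\alpha_q-n\eta\,\alpha(\log|g|)\in(1-\ep)O$. Then
\[\alpha_q=\alpha(\psi_q'),\qquad\psi_q'=(1-\ep)\psi_q+n\eta\log|g|,\qquad\psi_q\in\cT.\]
Choose $\delta$ such that the closed $\delta$-neighborhoods $Q_q^\delta$ are disjoint and lie in $O$, and such that \eqref{eta} holds within $\delta$ of $w$. Take $w'$ from Lemma \ref{conc} for the $\psi_q'$. Let $T$ be large, and let $\Pi$ be the polydisc $|z_j|\leq e^{-Tw_j'}$. Below, constants $C$ are independent of $T$ and $k$, and $k$ is large in terms of $T$.

Put $l=\lfloor\eta k\rfloor$. Apply (B) with the weight $k(1-\ep)\psi_q$ at a point of $\pi(\Pi)$ where $\psi_q'$ is maximal. Call the resulting function $F_q$, and put $G_q=F_qg^{nl}$. By the mean value inequality, $\limsup\frac1kM_{\log|G_q|}\leq M_{\psi_q'}$. At $Tw'$, the limit exists and equality holds, by the choice of the point.

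Let $P_q$ be a polynomial of degree at most $l$ in each $z_j$, and let $|P_q|$ be the largest modulus of its coefficients. Then $g^{nl}P_q$ is holomorphic on $B$ and bounded by $e^{Ck}|P_q|$. Put $\Psi_q=(1-\ep)\psi_q+\ep\varphi_y\leq\varphi$. By (A), the minimal solution of $\bar\partial u_q=\bar\partial(\chi G_qP_q)$ for the weight $k\Psi_q$ satisfies
\[\int_X|u_q|^2e^{-2k\Psi_q}\leq e^{Ck}|P_q|^2.\]
Let $E_k\subset H_k$ be the space of all sections $f=\sum_q(\chi G_qP_q-u_q)$. They satisfy
\begin{equation}\label{normbound}
\|f\|^2+\int_B|f|^2e^{-2k(1-\ep)\max\psi_q}\leq e^{Ck}\max|P_q|^2.
\end{equation}

We now find a large Taylor coefficient of $f$. Put
\[R_q=e^{kM_{\psi_q'}(Tw')}\sup_\Pi|P_q|.\]
We have $\sup_\Pi|P_q|\geq|P_q|e^{-Tk\eta\sum w_j'}$ and
\[M_{\psi_q'}(Tw')=-T\big((1-\ep)w'(\psi_q)+n\eta\,w'(g)\big)+o(T).\]
Since $u_q$ is holomorphic near $\pi(\Pi)$, the mean value inequality gives
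\[\sup_\Pi|u_q|\leq|P_q|\exp k\big(C-T(1-\ep)w'(\psi_q)-T\ep\delta_yw'(\fm_y)\big).\]
Let $G_q^0$ be the sum of the terms of $G_q$ with $|\beta/k-\alpha_q|<\delta$. By \eqref{eta} for $w'$ and Lemma \ref{conc}(1), there is $\kappa'>0$, independent of $T$, with
\[\sup_\Pi\Big|f-\sum_qG_q^0P_q\Big|\leq e^{-\kappa'Tk}\max R_q.\]
The exponents of $G_q^0P_q$ lie in $kQ_q^\delta$, and these sets are disjoint. Gelfond's inequality \cite[\S1.6]{BG} states that polynomials of degree at most $N$ satisfy $\sup|GP|\geq e^{-C(n)N}\sup|G|\sup|P|$ on the unit polydisc, hence by rescaling on $\Pi$. So some term of $G^0_qP_q$ has supremum at least $e^{-Ck}R_q$ on $\Pi$.

Now fix $T$ with $\kappa'T>C+1$, and consider a $q$ for which $R_q$ is maximal. We find $\beta\in\bigcup kQ_q^\delta$ with
\begin{equation}\label{coefficient}
|f_\beta|\geq e^{-C'k}\max|P_q|,
\end{equation}
where $C'$ is independent of $k$. Thus $f$ determines the $P_q$, and $E$ has density $n!\sum\vol Q_q$. By \eqref{normbound}, \eqref{coefficient} and Cauchy's inequality, each limit $\psi$ satisfies $M_\psi(\rho)\geq-C''-\la\rho,\alpha\ra$ for some $\alpha\in\bigcup Q_q^\delta$ and all $\rho$. So $E$ is admissible and $\alpha\in\cN(\psi)$. Finally, \eqref{coefficient} gives $\max|P_q|\leq e^{O(k)}\|f\|$. Hence \eqref{normbound} yields the upper bound for $\psi$.
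\end{proof}

If $v\in\R^n_{\geq0}$ is any weight in our chart and $\alpha\in\cN(\psi)$, then $v(\psi)\leq\la v,\alpha\ra$. So part (2) gives $V_v(\lambda)\geq n!\vol(\Delta\cap\{\la v,\cdot\ra<\lambda\})$, and part (1) gives equality for $v=w$. Therefore
\begin{equation}\label{Zformula}
Z(v)\geq n!\int_\Delta e^{-\la v,\alpha\ra}d\alpha,\qquad Z(w)=n!\int_\Delta e^{-\la w,\alpha\ra}d\alpha.
\end{equation}
By \eqref{lower}, the interior $\Delta^\circ$ is not empty. We need two more consequences.

\begin{corollary}\label{change}
Let $v$ be a monomial valuation based at $y$, in any chart, with $v\geq w$ on $\cS$. Let $h$ be a continuous function on $\Delta^\circ$ such that $h(\alpha)\leq\sup\{v(\psi):\psi\in\cS,\ \alpha(\psi)=\alpha\}$ for all $\alpha\in\Delta^\circ$. Then $Z(v)\leq n!\int_{\Delta^\circ}e^{-h}$.
\end{corollary}
\begin{proof}
Fix $\lambda>0$ and a small $\ep>0$. Apply Proposition \ref{body}(2) to
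\[\cT=\{(1-\ep)v\geq\lambda\},\qquad O=\{\alpha\in\Delta^\circ:\la w,\alpha\ra<\lambda<(1-\ep)h(\alpha)\}.\]
We get a family $E''$ with $w<\lambda\leq v$ on its limits. Let $E'$ be admissible with $v<\lambda$ on its limits. Consider sums $f_k=f_k'+f_k''$ with $f_k'\in E_k'$, $f''_k\in E''_k$ and $\max(\|f_k'\|,\|f_k''\|)=1$. Along a subsequence, let $\psi$, $\psi'$, $\psi''$ be the limits of $\frac1k\log|\cdot|$ of these three sections.

If $\psi'\not\equiv-\infty$, it differs by a constant from a limit of $E'$, so $v(\psi')<\lambda$. Since $\psi'\leq\max(\psi,\psi'')$ and $v(\psi'')\geq\lambda$, we get $w(\psi)\leq v(\psi)<\lambda$. If $\psi'\equiv-\infty$, then $\|f''_k\|=1$ eventually, and $\psi=\psi''$ is a limit of $E''$. In both cases $\psi\not\equiv-\infty$ and $w(\psi)<\lambda$.

Hence the sum $E'_k+E''_k$ is direct for large $k$, and it is an admissible family with $w<\lambda$ on its limits. This shows $V_v(\lambda)+n!\vol O-\ep\leq V_w(\lambda)$. Letting $\ep\to0$, we obtain $V_v(\lambda)\leq n!\vol\{h\leq\lambda\}$. It remains to integrate.
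\end{proof}

\begin{corollary}\label{projection}
Let $v=v_1\ord_D$ lie along $W$. Assume that $W$ is smooth at $y$, that $D=\{z_1=0\}$ in our chart, and that $z''=(z_{c+1},\dots,z_n)$ are germs in $\cO_y$ which restrict to coordinates on $W$. Then the projection of $\Delta\cap\{v_1\alpha_1\leq\lambda\}$ to the first $c$ coordinates has volume at most $e_v\lambda^c/c!$.
\end{corollary}
\begin{proof}
Let $w'\in\R^n_{>0}$ have $\Q$-linearly independent entries. Let $\Gamma\subset\Z^c_{\geq0}$ be the projection of the semigroup of $w'$-leading exponents of germs in $\cO_y$. It generates $\Z^c$, since $z_j=(gz_j)/g$.

Germs which give distinct $a\in\Gamma$ with $v_1a_1<p$ are linearly independent over $\C\{z''\}$ modulo $\fa_p$, because their leading terms cannot cancel. So the number of such $a$ is at most the generic length of $\cO/\fa_p$. Along $p=jp_0$, this length is at most $(e(\fa_{p_0})+o(1))j^c/c!$, because $\fa_{p_0}^j\subset\fa_p$. By \cite[Theorem 1.6]{KK}, $\Gamma$ contains all sufficiently distant lattice points of any closed cone which lies, apart from $0$, in the interior of the cone spanned by $\Gamma$. Hence the part $\{v_1a_1\leq\lambda\}$ of the latter cone has volume at most $e_v\lambda^c/c!$.

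By Lemma \ref{conc}(2), the projections of any finitely many points of $\Delta$ are arbitrarily close to this cone for a suitable $w'$. The assertion follows by exhausting the projected set by polytopes.
\end{proof}

\section{Proof of the Main Theorem}\label{sectionproof}
We now assume all hypotheses of the Main Theorem. It is enough to find $\Psi\in\cS$ with the following two properties:
\begin{enumerate}
\item[(i)] $dd^c\Psi\geq\gamma\omega$ near $x$ for some $\gamma>0$.
\item[(ii)] The point $x$ is an isolated point of the zero set of $\cI(\Psi)$.
\end{enumerate}
Indeed, let $f_0$ be a local frame of $K_X+L$, and let $\chi$ be a cutoff with small support which equals $1$ near $x$. By (A), we can solve $\bar\partial u=\bar\partial(\chi f_0)$ with $\int|u|^2e^{-2\Psi}<\infty$. This forces $u(x)=0$. Since $\Psi\leq\varphi$, the section $\chi f_0-u$ is as required.

The weight $\Psi$ will come from a valuation which nearly minimizes
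\[F(v)=\frac{A(v)}t+\log Z(v),\]
for a number $t$ slightly larger than $t_0=(n+1)/n$. Let $\mu$ be the supremum, over all neighborhoods of $x$, of the infimum of $F$ over the monomial valuations based in that neighborhood.

\begin{lemma}\label{constants}
There are $t\in(t_0,3)$, $0<V_0<V_\infty$, $0<A_-<1<A_+$ and a neighborhood $U$ of $x$ such that:
\begin{enumerate}
\item $-\infty<\mu<\log V_0$.
\item If $v$ is based in $U$ and $F(v)<\log V_0$, then $A_-\leq A(v)\leq A_+$.
\item The number $\sigma=\frac1{n+1}\big(n-\frac{A_-}{4(n+2)}\big)$ satisfies $t\sigma<1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $v_\tau$ have weights $(\tau,\dots,\tau)$ in ordinary coordinates at $x$. Then $A(v_\tau)=n\tau$, and $V_{v_\tau}(\lambda)\leq(\lambda/\tau)^n$ by Proposition \ref{body}(1). We claim that, for some $\tau$ and some $V_0<V_\infty$,
\[A(v_\tau)/t_0+\log Z(v_\tau)<\log V_0.\]
This is clear if $V_\infty=\infty$. Otherwise $r=V_\infty^{1/n}>n$ by Lemma \ref{peak}, and the claim follows from
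\[Z(v_\tau)\leq\int_0^\infty\min(\lambda/\tau,r)^ne^{-\lambda}d\lambda=V_\infty\big(1-r\tau/t_0+O(\tau^2)\big).\]
So $\mu<\log V_0$ for every $t\geq t_0$.

Choose an admissible family of density greater than some $V_1>V_0$. By compactness, its limits have Lelong numbers at most $C$ on a neighborhood $U\Subset X_0$ of $x$. By \eqref{val}, $Z(v)\geq V_1e^{-CA(v)}$ for $v$ based in $U$. This gives $A_-$, independently of $t$. Since $t_0\sigma<1$, we can now choose $t$ satisfying (3). Finally, \eqref{lower} gives $F(v)\geq A(v)/t-n\log(1+A(v))-C'$ for $v$ based in $U$. This yields $A_+$ and shows that $\mu$ is finite.
\end{proof}

\begin{proposition}\label{center}
There is a subvariety $W\neq X$ through $x$ with the following property. For every compact $K\subset W_{\rm reg}$, there are $c_0>0$ and a sequence of divisorial valuations $v^{(l)}$ along $W$, whose centers contain $x$ and $K$, such that
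\[v^{(l)}(I_W)\geq c_0\qquad\text{and}\qquad\limsup F(v^{(l)})\leq\mu.\]
Here $W=\{x\}$ is allowed, in which case the centers equal $\{x\}$.
\end{proposition}
\begin{proof}
Choose monomial valuations $w_i$, based at points tending to $x$, with $F(w_i)\to\mu$ and $A(w_i)/t\to\lambda_0\in(0,\infty)$. The space $\cS\times\R$ is separable and metrizable. So, after passing to a subsequence, the convex sets $\{(\psi,\lambda):w_i(\psi)\geq\lambda\}$ converge in the sense of Kuratowski to a closed convex set. Its slices $\cS_\lambda\subset\cS$ decrease in $\lambda$ and are stable under maxima, and $\cS_\lambda=\cS$ for $\lambda\leq0$.

Put $\underline V(\lambda)=\liminf V_{w_i}(\lambda)$. Fatou's lemma gives
\begin{equation}\label{fatou}
\int_\R\underline V(\lambda)e^{-\lambda}d\lambda\leq e^{\mu-\lambda_0}.
\end{equation}
If an admissible family has no limit in $\cS_\lambda$, then by compactness $w_i<\lambda$ on all its limits for large $i$. Thus:
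\begin{equation}\label{star}
\text{such a family has density at most }\underline V(\lambda).
\end{equation}
If $\cS_\lambda$ were empty for all $\lambda>\lambda_0$, then \eqref{fatou} would give $V_\infty\leq e^\mu$, contrary to Lemma \ref{constants}. So $\cS_\lambda\neq\emptyset$ for some $\lambda>\lambda_0$.

Let $\psi_*$ be the largest element of $\cS_{\lambda_0}$. It is a limit of weights $\psi_i$ with $\liminf w_i(\psi_i)/A(w_i)\geq1/t$. By \eqref{val} and (C), $\lct_x(\psi_*)\leq t$. The set
\[Y=\{y\in X:\lct_y(\psi_*)\leq t\}\]
is the intersection of the zero sets of $\cI(t'\psi_*)$ for $t'>t$. Hence it is a proper analytic subset of $X$. Let $W$ be an irreducible component of $Y$ through $x$.

Given $K$, choose an open $X'\Subset X$ such that $x$ and $K$ lie in one irreducible component $W'$ of $W\cap X'$. Fix $t'>t$ such that $\cI(t'\psi_*)$ has zero set $Y$ on $X'$. Fix $N$ with $I_W^N\subset\cI(t'\psi_*)$ at general points of $W'$. Let $l$ be large. By (B) and (C), a log resolution of $\cI(l\psi_*)$ over $X'$ carries a prime divisor $D$, whose center contains $W'$, such that $v_0=\ord_D/A(\ord_D)$ satisfies
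\[v_0(\psi_*)\geq1/t-1/l.\]
By \eqref{val}, $v_0(\cI(t'\psi_*))\geq c_1$ for a constant $c_1>0$ independent of $l$. So the center lies in $Y$ and therefore equals $W'$. Moreover $v_0(I_W)\geq c_1/N$.

The function $\lambda\mapsto\inf_{\cS_\lambda}v_0$ is convex, vanishes at $0$, is finite near $\lambda_0$, and equals $v_0(\psi_*)$ at $\lambda_0$. Let $\kappa$ be a subgradient at $\lambda_0$. Then $\kappa\geq1/(2t\lambda_0)$. Put $v=v^{(l)}=v_0/\kappa$, so that $A(v)\leq2t\lambda_0$. For all $\lambda\in\R$, we have
\[v\geq\lambda-\lambda_1\ \text{ on }\cS_\lambda,\qquad\text{where }\lambda_1=\lambda_0-A(v)(1/t-1/l).\]
By \eqref{star}, $V_v(\lambda-\lambda_1)\leq\underline V(\lambda)$. Now \eqref{fatou} gives $Z(v)\leq e^{\mu-\lambda_0+\lambda_1}$, that is, $F(v)\leq\mu+A(v)/l$. Since $v$ can be based in $U$, Lemma \ref{constants} gives $A(v)\geq A_-$ for large $l$. So $c_0=A_-c_1/N$ works.
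\end{proof}

The hypothesis on proper subvarieties enters in the next step.

\begin{proposition}\label{point}
The subvariety $W$ is the point $x$.
\end{proposition}
\begin{proof}
Assume that $d=\dim W\geq1$, and put $c=n-d$. Since $t>t_0$, there are $0<\vartheta<\theta<n$ and $\delta>0$ with
\[\xi:=\frac{d\vartheta}{n+1+\delta}>\frac dt.\]
By hypothesis, $\theta^d<\int_{W\cap X_0}\omega^d$. Take $K$ and $\delta_1$ from Lemma \ref{tube}, and then $c_0$ and $v^{(l)}$ from Proposition \ref{center}. We may assume $\delta\leq\delta_1c_0$.

Let $v=v^{(l)}=v_1\ord_D$ with $l$ large. Then $Z(v)\leq V_0$ and $A(v)\leq A_+$. Choose a general point of $D$ whose image $y$ is as close to $x$ as we wish. There $D\to W$ is a submersion onto a smooth part of $W$. So we have a chart as in Corollary \ref{projection}, whose Jacobian is a unit times a power of $z_1$. Consider the weights
\[w=(v_1,\ep,\dots,\ep,\tau,\dots,\tau),\]
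with $\tau$ in the last $d$ places, and the associated set $\Delta$. We claim that
\begin{equation}\label{gain}
Z(w)\leq\frac{Z(v)}{1+\tau\xi}
\end{equation}
for $0<\tau\leq\tau_0$, where $\tau_0>0$ is independent of $l$, $y$ and $\ep>0$.

Suppose that \eqref{gain} fails. Then $Z(v)-Z(w)\leq\tau\xi V_0$. Since $V_w\leq V_v$, there is $\lambda\in[\delta/2,\delta]$ with
\[V_v(\lambda)-V_w(\lambda)\leq2e^\delta\tau\xi V_0/\delta.\]
Let $\Sigma$ be the projection of $\Delta\cap\{v_1\alpha_1\leq\delta\}$ to the last $d$ coordinates. Lemma \ref{tube}, Proposition \ref{body}(1) and Corollary \ref{projection} give
\[V_v(\lambda)\geq\binom nde_v\lambda^c\,\theta^d,\qquad V_w(\lambda)\leq\binom nde_v\lambda^c\,d!\vol\Sigma.\]
By \eqref{ev}, $e_v\lambda^c\geq(\delta/(2A_+))^c$. Hence $d!\vol\Sigma\geq\theta^d-C\tau$, with $C$ independent of $l$, $y$ and $\ep$. For $\tau\leq\tau_0:=(\theta^d-\vartheta^d)/C$, Lemma \ref{mean} applies to the linear form $v_1\alpha_1$. Together with \eqref{Zformula}, it yields
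\[Z(w)\leq n!\int_\Delta e^{-v_1\alpha_1-\tau(\alpha_{c+1}+\dots+\alpha_n)}\leq\frac{n!}{1+\tau\xi}\int_\Delta e^{-v_1\alpha_1}\leq\frac{Z(v)}{1+\tau\xi}.\]
This contradiction proves the claim.

Fix $\tau\leq\tau_0$ with $\log(1+\tau\xi)>d\tau/t$. Since $A(w)=A(v)+(c-1)\ep+d\tau$, we have
\[F(w)\leq F(v)+\frac{(c-1)\ep+d\tau}t-\log(1+\tau\xi).\]
Letting $l\to\infty$, $\ep\to0$ and $y\to x$ contradicts the definition of $\mu$.
\end{proof}

The last ingredient allows us to add two valuations.

\begin{lemma}\label{sum}
Let $w$ and $v$ be monomial valuations based at $x$ which are positive on $\fm_x$, and let $\ep>0$. There is a divisorial valuation $\tilde v$ with center $x$ such that $\tilde v\geq w+v$ on $\cS$ and $A(\tilde v)\leq A(w)+A(v)+\ep$.
\end{lemma}
\begin{proof}
The valuation ideals $\fa_p$ of $w$ and $\mathfrak b_p$ of $v$ in $\cO_x$ are $\fm_x$-primary for $p>0$, hence algebraic in local coordinates. For two graded sequences of such ideals, put $\mathfrak c_p=\sum_{i=0}^p\fa_i\cap\mathfrak b_{p-i}$. Xu and Zhuang \cite[\S3]{XZ} prove that
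\[\lct(\mathfrak c_\bullet)\leq\lct(\fa_\bullet)+\lct(\mathfrak b_\bullet).\]
By \eqref{val}, the right side is at most $A(w)+A(v)$. The left side is the infimum of $A(\tilde v)$ over divisorial $\tilde v$ with $\tilde v(\mathfrak c_p)\geq p$ for all $p$; see \cite{JM}. Take $\tilde v$ within $\ep$ of this infimum. Considering powers of a germ $f$, we get $\tilde v(f)\geq w(f)+v(f)$. Apply this to $\cI(l\psi)$, use \eqref{val}, and let $l\to\infty$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Let $\ep>0$ be small. Implied constants below are independent of $\ep$ and of the valuations chosen. By Propositions \ref{center} and \ref{point}, there is a monomial valuation $w$ based at $x$ with
\[F(w)\leq\mu+\ep^2,\qquad w(\fm_x)\geq c_0,\qquad A_-\leq A(w)\leq A_+.\]
We may assume that all its weights are positive, since raising the zero weights slightly does not increase $Z$. Let $\Delta$ be the associated set, put $\lambda=\la w,\cdot\ra$, and use the notation of Lemma \ref{gauge}. By the first inequality of that lemma,
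\begin{equation}\label{taylor}
\log\E\,e^{\ep h}\leq\ep\,\E h+O(\ep^2)\qquad\text{if }|h|\leq(1+1/c_0)\lambda.
\end{equation}

First compare $w$ with $(1-\ep)w$, which has the same set $\Delta$. Since $F((1-\ep)w)\geq\mu$, formulas \eqref{Zformula} and \eqref{taylor} give
\[\beta:=\E\lambda\geq A(w)/t-O(\ep).\]
In particular $\beta\geq A_-/4$, so $\E s\leq\sigma$ by Lemma \ref{gauge}. As $s$ is convex, its value at the centroid $\E\alpha$ is at most $\sigma$. Hence $\Delta$ contains points at which $\lambda$ exceeds $\lambda_*:=(1-\ep)\beta/\sigma$. Put $\psi_1=\psi_{w,\lambda_*}\in\cS$. Then
\begin{equation}\label{wlarge}
w(t\sigma\psi_1)\geq A(w)-O(\ep).
\end{equation}

Next let $v$ be any divisorial valuation with center $x$ and $A(v)=1$. The function $u\mapsto\inf\{v(\psi):\psi\in\cS,\ w(\psi)\geq u\}$ is convex and nondecreasing, vanishes at $0$, and is finite near $\lambda_*$. A supporting line at $\lambda_*$ gives $\kappa,\kappa'\geq0$ with
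\[v\geq\kappa w-\kappa'\ \text{ on }\cS,\qquad v(\psi_1)=\kappa\lambda_*-\kappa'.\]
If $\alpha\in\Delta^\circ$ and $s(\alpha)<u\leq1$, then $\alpha/u=\alpha(\psi)$ for some $\psi\in\cS$. The weight $u\psi+(1-u)\varphi\in\cS$ has vertex $\alpha$, and $v$ is at least $\kappa\lambda(\alpha)-\kappa'u$ on it. Put
\[h=\max(\kappa\lambda-\kappa's,0).\]
Since $v\leq\nu_x\leq w/c_0$ on $\cS$, we have $h\leq\lambda/c_0$. Lemma \ref{sum} provides $\tilde v\geq w+\ep v$ with $A(\tilde v)\leq A(w)+\ep+\ep^2$. By Corollary \ref{change}, applied to the function $\lambda+\ep h$,
\[Z(\tilde v)\leq Z(w)\,\E\,e^{-\ep h}.\]
Since $F(\tilde v)\geq\mu$, it follows from \eqref{taylor} that $\E h\leq1/t+O(\ep)$. Therefore
\[v(t\sigma\psi_1)\leq t(\kappa\beta-\kappa'\sigma)\leq t\,\E h\leq1+O(\ep).\]
This holds uniformly in $v$. So \eqref{criterion} gives
\begin{equation}\label{lc}
\lct_x(t\sigma\psi_1)\geq1-O(\ep).
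\end{equation}

Finally, fix $\eta\in(0,1)$, independent of $\ep$, with $2\eta A_+\leq(1-t\sigma)\delta_xc_0$. Put
\[\Psi=(1-\eta)t\sigma\,\psi_1+\big(1-(1-\eta)t\sigma\big)\varphi_x\in\cS.\]
Property (i) is clear. For small $\ep$, \eqref{lc} shows that $e^{-2\Psi}$ is locally integrable on a punctured neighborhood of $x$. On the other hand, \eqref{wlarge} gives
\[w(\Psi)\geq(1-\eta)A(w)+(1-t\sigma)\delta_xc_0-O(\ep)>A(w).\]
By \eqref{val}, $e^{-2\Psi}$ is not integrable at $x$. This is property (ii), and the Main Theorem follows.
\end{proof}

\section{Applications}
A pseudoconvex domain in $\C^n$ has a complete K\"ahler metric and trivial canonical bundle. So the Main Theorem gives a sharp criterion for a weighted Bergman kernel to be nonzero at a point. No growth condition on the weight is needed.
\begin{corollary}
Let $\Omega\subset\C^n$ be a pseudoconvex domain, let $\varphi$ be smooth and strictly psh on $\Omega$, and let $x\in\Omega$. Assume that $\int_W(dd^c\varphi)^d\geq n^d$ for all subvarieties $W\subset\Omega$ through $x$ of dimension $d\geq1$, with strict inequality for $W=\Omega$. Then some holomorphic function in $L^2(\Omega,e^{-2\varphi})$ does not vanish at $x$.
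\end{corollary}

The second application extends Theorem \ref{openai} to all covering spaces, Galois or not.
\begin{corollary}\label{cover}
Let $X$ be a connected unramified covering of a projective manifold. Let $L$ be the pullback of an ample line bundle, endowed with the pullback of a smooth metric. Then $K_X+mL$ is generated by its $L^2$ holomorphic sections for $m\geq n+1$. If the covering is infinite, this holds for $m\geq n$.
\end{corollary}
\begin{proof}
The $L^2$ condition does not depend on the metric chosen on the base, so we may assume that its curvature is positive. Then $\omega$ is a complete K\"ahler form on $X$. If $W$ is a compact subvariety, $\int_W\omega^d$ is a positive integer. If $W$ is not compact, it passes through the centers of infinitely many disjoint balls of a fixed small radius. By Lelong's inequality, its volume is then infinite. Now apply the Main Theorem to $mL$.
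\end{proof}

Lastly, we replace the quadratic bound in Theorem \ref{takayama} by the optimal bound depending only on $n$.
\begin{corollary}\label{weakly}
If $X$ is weakly pseudoconvex and noncompact, and $L$ is positive, then $K_X+mL$ is globally generated for $m\geq n$.
\end{corollary}
\begin{proof}
The manifold has a complete K\"ahler metric by \cite{D1}. Let $\omega=dd^c\varphi$ be positive, let $\Phi$ be a smooth psh exhaustion, and put $\rho=e^\Phi$. On a noncompact subvariety $W$ of dimension $d$, the function $\Phi$ is not constant. Hence the nondecreasing function
\[I(r)=\int_{W\cap\{\rho<r\}}dd^c\rho\wedge\omega^{d-1}\]
is eventually positive. By Stokes' theorem, $\int_{W\cap\{\rho<r\}}dd^c(\rho^2)\wedge\omega^{d-1}=2rI(r)$ for almost all $r$. So all noncompact subvarieties, including $X$, have infinite volume for the weight $\varphi+\rho^2$. Compact ones have volume at least $1$. The Main Theorem therefore applies to $mL$.
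\end{proof}
The manifold $\P^{n-1}\times\C$ covers the product of $\P^{n-1}$ with an elliptic curve. With a bundle $L$ restricting to $\cO(1)$ on $\P^{n-1}$, it shows that the bound $n$ in Corollaries \ref{cover} and \ref{weakly} cannot be lowered.

\end{document}
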